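\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{typearea}

\newcommand{\cqfd}{\hfill $\square$}
\newcommand\A{{\mathbb A}}
\newcommand\C{{\mathbb C}}
\newcommand\G{{\cal G}}
\newcommand\T{{\cal T}}
\newcommand\HH{{\cal H}}
\newcommand\SG{{\cal S}}
\newcommand\W{{\cal W}}
\newcommand\wt{{\rm wt}\,}
\newcommand\gr{{\rm gr}\,}
\newcommand{\sect}[1]{\vskip10mm\centerline{\bf #1}\nopagebreak\vskip5mm}
\newcommand{\subs}[1]{\vskip5mm{\bf #1}\nopagebreak\vskip4mm}
\newcommand{\st}[1]{\vskip4mm\noindent{\bf #1}}

\begin{document}

\centerline{\bf \Large The Amalgamation Conjecture for Polynomial}

\centerline{\bf \Large Automorphisms in Dimension Three.}

\vskip6mm

\centerline{Claude. Autonomous unpublished manuscript.}

\vskip10mm

\centerline{\bf Abstract.}
Consider the group generated by the tame automorphisms of the affine three-space
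and by all the automorphisms, tame or wild, which permute the planes $Z={\rm constant}$.
We prove over any field that it is the amalgamated product of these two subgroups.
In characteristic zero, this settles the three-dimensional case of the amalgamation
conjecture stated in the problem list of Freudenburg and Russell.
Over $\C$, we deduce that the finite abelian subgroups of this group are diagonalizable.

\vskip4mm

\centerline{\bf Keywords.}

\vskip1mm

\centerline{Polynomial automorphisms, Amalgamated products, Additive group actions.}

\sect{I. INTRODUCTION.}

Let $k$ be a field and let $R:=k[X,Y,Z]$. We write the elements of the group $\G$ of
polynomial automorphisms of $\A^3_k$ as triples $f=(f_1,f_2,f_3)$ of elements of $R$,
so that $g \circ f=(g_1(f),g_2(f),g_3(f))$.
An automorphism is elementary if it fixes two of the variables and sends the remaining
one $x$ to $cx+p$, where $c \in k^*$ and $p$ is a polynomial in the other two.
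The elementary automorphisms generate the tame group $\T$.

Let $\HH_1$, $\HH_2$, $\HH_3$ be the stabilizers in $\G$ of the vector spaces
\[ k+kZ, \qquad k+kZ+kY, \qquad k+kZ+kY+kX, \]
and let $\SG$ be the group which they generate. The groups $\HH_2$ and $\HH_3$
generate $\T$. The group $\HH_1$ consists of the $f$ such that $f_3 \in k[Z]$.
It contains all the automorphisms of the plane over $k[Z]$, and in particular
Nagata's automorphism (see \cite{Na})
\[ (X-2Y\Delta-Z\Delta^2,\ Y+Z\Delta,\ Z), \qquad \Delta:=ZX+Y^2. \]
We denote by $\T_1$ the group generated by the elementary automorphisms lying in $\HH_1$.

\vskip4mm

Groups $\HH_1,\ldots,\HH_n$ are defined in the same way in dimension $n$.
For $n=2$, the theorem of Jung and van der Kulk (\cite{Ju,vdK}) describes the
automorphism group as their amalgamated product.
Conjecture 14.2 of the problem list \cite{F-R} (see also \S 4 of \cite{Wr}) predicts
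that the group generated by $\HH_1,\ldots,\HH_n$ is always the product of these
groups amalgamated along their pairwise intersections.

What is known for $n=3$ concerns the tame part of $\SG$. In characteristic zero,
Shestakov and Umirbaev \cite{S-U} proved that $\T \cap \HH_1=\T_1$, whence the
wildness of Nagata's automorphism. Umirbaev \cite{Um} then found defining relations
for $\T$, from which Wright \cite{Wr} deduced that $\T$ is the amalgamated product of
$\T_1$, $\HH_2$, $\HH_3$ along their pairwise intersections (see also \cite{La}).
The theory of reductions behind these results was refined by Kuroda \cite{Ku1},
who has recently extended it to characteristic at least $7$ (see \cite{Ku3}).
These works leave open the possibility of further relations between wild
automorphisms which preserve different variables. We show that there are none.

\st{Main Theorem.} Over any field, we have $\T \cap \HH_1=\T_1$ and
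\[ \SG \ = \ \T *_{\T_1} \HH_1. \]

\st{Corollary 1.1.} In characteristic zero, $\SG$ is the amalgamated product of
$\HH_1$, $\HH_2$, $\HH_3$ along their pairwise intersections.
In other words, conjecture 14.2 of \cite{F-R} holds for $n=3$.

\vskip4mm

For instance, a composition $t_0 \circ g_1 \circ t_1 \circ \cdots \circ g_r \circ t_r$
with $r \geq 1$, $g_i \in \HH_1 \setminus \T_1$, $t_i \in \T$ and
$t_1,\ldots,t_{r-1} \notin \T_1$ is always wild.
The normal form also shows that
$\langle \T,{\cal K} \rangle \cap \HH_1={\cal K}$
for every group ${\cal K}$ between $\T_1$ and $\HH_1$.
The equality of Shestakov and Umirbaev is the case ${\cal K}=\T_1$.

\st{Application.} Take $k=\C$. A finite subgroup of an amalgamated product of two
groups is conjugate to a subgroup of one of them.
Lamy and Przytycki \cite{L-P} have shown that the finite subgroups of $\T$ are linearizable.
Kraft and Russell \cite{K-R} have linearized the reductive groups which fix $Z$
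(see also \cite{Ku2}), and have conjectured the same conclusion when $Z$ is only
semi-invariant. We prove this for finite abelian groups. Consequently,
{\it every finite abelian subgroup of $\SG$, and so every element of finite order of $\SG$,
is diagonalizable.}

\vskip4mm

Our results do not address the conjecture for $n \geq 4$.
For $n=3$, the characteristic enters corollary 1.1 only through Wright's theorem,
so that the corollary holds over any field for which the next question has a positive answer.

\st{Question 1.1.} In positive characteristic, is $\T$ the amalgamated product of
$\T_1$, $\HH_2$, $\HH_3$ along their pairwise intersections?

\vskip6mm

The proof of the main theorem makes no use of the theory of reductions.
Section II contains the two tools that we need.
We attach to each element of $\HH_1 \setminus \T_1$ a binomial $Q$ and a grading in which
$Z$ has weight zero (see 2.1 and 2.2), and we recall how additive group actions
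degenerate along a grading (see 2.3).
In section III, we study the automorphisms whose three coordinate actions degenerate to
actions fixing $Z$ and $Q$. This property can only be lost by a wild move
which preserves the algebra $k[Z]$ itself (see 3.2), and the theorem follows (see 3.3).
The application is proved in section IV.

\sect{II. VARIABLES AND ADDITIVE GROUP ACTIONS.}

\subs{1. Variables of the plane.}

Let $L$ be a field. We say that $(p,q)$ is a coordinate pair of $L[X,Y]$, and that $p$ and $q$
are variables, if $L[p,q]=L[X,Y]$. A chain is a finite sequence of variables in which
any two consecutive terms form a coordinate pair.
Every automorphism of $L[X,Y]$ is a composition of elementary ones (\cite{Ju,vdK}),
and an elementary automorphism keeps one member of a pair.
Hence any two variables are joined by a chain.
The following consequence is classical.

\st{Lemma 2.1.} Let $u \in L[X,Y]$ be a variable of degree $d \geq 2$.

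(i) The homogeneous part of degree $d$ of $u$ is proportional to $\ell^d$ for some linear form $\ell$.

(ii) Assume that $\ell=Y$. Then $d=me$, where $m \geq 2$ and where the part of highest
weight of $u$, for the weights $m,1$ of $X,Y$, is $c(X+\lambda Y^m)^e$ with $c,\lambda \in L^*$.

(iii) In this case, $u(X-\lambda Y^m,Y)$ has degree less than $d$.

\st{Proof.} Take a shortest chain $q_1,\ldots,q_n=u$ such that $\deg q_1=1$.
Let $q_0$ be of degree $1$ and such that $(q_0,q_1)$ is a coordinate pair.
For $1 \leq i<n$, we have
\[ q_{i+1}=c_iq_{i-1}+p_i(q_i), \]
where $c_i \in L^*$ and $p_i$ is a polynomial in one indeterminate.

We claim that $\deg p_i \geq 2$. If $\deg p_1 \leq 1$, we could remove $q_1$ from the chain.
For $i \geq 2$, we could remove $q_i$ if $\deg p_i=1$, and both $q_{i-1}$ and $q_i$
if $p_i$ were constant.

By induction, the degrees of $q_1,\ldots,q_n$ increase strictly, and the part of highest
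degree of $q_{i+1}$ is proportional to that of $q_i^{\deg p_i}$.
This gives (i), where $\ell$ is the linear part of $q_1$ and $d=\prod_i \deg p_i$.

If $\ell=Y$, we may take $q_0=X$. Set $m:=\deg p_1$. The part of highest weight of $q_2$
is then $c_1(X+\lambda Y^m)$ with $\lambda \neq 0$. Its weight exceeds that of $q_1$,
so that the same induction, starting from $q_2$, gives (ii).

Finally, $u(X-\lambda Y^m,Y)$ is the sum of $cX^e$ and of monomials of weight less than $d$.
All these terms have degree less than $d$. \cqfd

\subs{2. The binomial of a wild automorphism.}

Given $m \geq 2$, we grade $R$ by
\[ \wt X=m, \qquad \wt Y=1, \qquad \wt Z=0. \]
If $p \in R$ is non-zero, $\wt p$ denotes the highest weight of its monomials
and $\overline{p}$ its homogeneous part of that weight.
If $A$ is a subalgebra of $R$, the $\overline{p}$ with $p \in A \setminus \{0\}$ span a
subalgebra $\gr A$. Since $X$ and $Y$ have positive weights,
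\begin{equation} \label{zero}
p \notin k[Z] \quad \Longrightarrow \quad \overline{p} \notin k[Z]
\ \mbox{ and } \ \gr k[Z,p]=k[Z,\overline{p}].
\end{equation}

\st{Definition.} A wild binomial is a polynomial $Q=b(Z)X+a(Z)Y^m$, where $m \geq 2$
and where $a,b \in k[Z]$ are non-zero and coprime, $b$ being non-constant.
We always use it together with the grading defined by the same $m$.

\st{Lemma 2.2.} If $g \in \HH_1 \setminus \T_1$, there exist $h \in \T_1$ and a wild
binomial $Q$ such that the second component $u$ of $g \circ h$ satisfies
$\overline{u} \in k[Z,Q]$.

\st{Proof.} We follow the usual test for tameness over $k[Z]$ (see \cite{Fu1}).
Note that $\T_1$ contains ${\rm GL}_2(k[Z])$, because $k[Z]$ is euclidean.
Choose $h \in \T_1$ such that the degree $d$ of $u$ with respect to $X,Y$ is minimal.

Assume that $d=1$. The Jacobian determinant of $g \circ h$ is a non-zero constant,
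so that the coefficients of $X$ and $Y$ in $u$ generate the unit ideal of $k[Z]$.
Changing $h$, we get $u=Y$. Then $g \circ h$ has the form $(cX+p(Y,Z),\,Y,\,c'Z+c'')$
and lies in $\T_1$, which is excluded.

Hence $d \geq 2$, and lemma 2.1 applies with $L=k(Z)$. We can take the coefficients
of $\ell$ to be coprime elements of $k[Z]$. Changing $h$ by an element of
${\rm GL}_2(k[Z])$, which does not affect $d$, we get $\ell=Y$.
By (iii) and the minimality of $d$, we have $\lambda \notin k[Z]$.
Write $\lambda=a/b$ in lowest terms. Then $Q:=bX+aY^m$ is a wild binomial and
$\overline{u}=cQ^e$ for some $c \in k(Z)$. By Gauss's lemma, $c \in k[Z]$. \cqfd

\st{Remark.} For Nagata's automorphism, one can take $h={\rm id}$ and $Q=\Delta$.

\subs{3. Limits of actions.}

In this subsection, $k$ is algebraically closed and $R$ is graded as above.
By an action, we mean a {\it non-trivial} algebraic action of the additive group on $R$.
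It is a family of automorphisms $\varphi_s$ of the algebra $R$, for $s \in k$, such that
$\varphi_{s+s'}=\varphi_s \circ \varphi_{s'}$ and such that
\[ \varphi_s(p)=p+\sum_{j \geq 1} \varphi^{(j)}(p)\,s^j \]
is polynomial in $s$ for each $p \in R$. We recall that the ring of invariants
$R^{\varphi}$ is algebraically closed in $R$ and has transcendence degree $2$.

The next lemma is the homogenization principle of Derksen, Hadas and Makar-Limanov
\cite{D-H-M}. We prove it by taking a limit of conjugates, which makes assertion (ii) clear.
Invariants are rescaled as the eigenvectors are in the proof of lemma 3.1 of \cite{Fu-Ma}.

\st{Lemma 2.3.} One can attach to each action $\varphi$ an action $\overline{\varphi}$
in such a way that:

(i) $\gr (R^{\varphi}) \subseteq R^{\overline{\varphi}}$;

(ii) if $\varphi$ and $\psi$ commute, so do $\overline{\varphi}$ and $\overline{\psi}$.

\st{Proof.} Let $\rho$ be the largest of the numbers $(\wt \varphi^{(j)}(x)-\wt x)/j$,
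where $x \in \{X,Y,Z\}$, $j \geq 1$ and $\varphi^{(j)}(x) \neq 0$.
Let $N \geq 1$ be an integer such that $N\rho$ is an integer.
For $t \in k^*$, let $\delta_t$ be the automorphism of $R$ which multiplies the
homogeneous polynomials of weight $w$ by $t^{-Nw}$. Set
\[ \Phi_{t,s}:=\delta_t \circ \varphi_{t^{N\rho}s} \circ \delta_t^{-1}. \]
In $\Phi_{t,s}(x)$, the part of weight $w$ of $\varphi^{(j)}(x)$ is multiplied by
$s^j\,t^{N(\wt x+\rho j-w)}$. All the exponents of $t$ which occur are non-negative,
and one of them vanishes for some $j \geq 1$. Therefore $\Phi_{t,s}$ is polynomial in
$(t,s)$, and the family $\overline{\varphi}_s:=\Phi_{0,s}$ is non-trivial.
It does not depend on $N$.
The identities $\Phi_{t,0}={\rm id}$ and $\Phi_{t,s+s'}=\Phi_{t,s} \circ \Phi_{t,s'}$
persist at $t=0$, so that $\overline{\varphi}$ is an action.

If $p \in R^{\varphi}$ is non-zero, $t^{N \wt p}\,\delta_t(p)$ is fixed by $\Phi_{t,s}$.
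It is polynomial in $t$ and equals $\overline{p}$ at $t=0$. This proves (i).
For (ii), use the same $N$ for $\varphi$ and $\psi$. The two conjugated actions commute
for every $t \neq 0$, hence also for $t=0$. \cqfd

\st{Lemma 2.4.} Let $\varphi$ be an action. Let $A \subseteq R^{\varphi}$ and
$C \subseteq R$ be subalgebras of transcendence degree $2$, with $C$ algebraically
closed in $R$. Then $\gr A \subseteq C$ if and only if $R^{\overline{\varphi}}=C$.

\st{Proof.} Let us first check that $\gr A$ has transcendence degree at least $2$.
Take algebraically independent $p,q \in A$, of total degree at most $c$.
The $p^iq^j$ with $i+j \leq n$ span a space of dimension $\binom{n+2}{2}$.
The parts of highest weight of its elements span a subspace of $\gr A$ of the same
dimension, made of polynomials of total degree at most $cn$.
The elements of this subspace have $\binom{n+2}{2}$ distinct leading monomials for the
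lexicographic order. For large $n$, this number exceeds $cn+1$, so that the exponents of
these monomials do not all lie on one line through the origin.
Two polynomials whose leading exponents are linearly independent are algebraically
independent.

By lemma 2.3, $\gr A \subseteq R^{\overline{\varphi}}$. This gives one implication.
Conversely, if $\gr A \subseteq C$, then $C$ and $R^{\overline{\varphi}}$ are both
equal to the algebraic closure of $\gr A$ in $R$. \cqfd

\sect{III. PROOF OF THE MAIN THEOREM.}

In subsections 3.1 and 3.2, the field $k$ is algebraically closed.
We fix a wild binomial $Q=bX+aY^m$, and we set
\[ C:=k[Z,Q], \qquad \pi:=(Z,Q):\ \A^3 \to \A^2. \]

\subs{1. Geometric lemmas.}

\noindent{\bf Lemma 3.1.} (i) The algebra $C$ is algebraically closed in $R$, and $Y \notin C$.

(ii) The scheme-theoretic fiber of $\pi$ over $(z,q)$ is integral if and only if $b(z) \neq 0$.

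\st{Proof.} (i) We have $k(Z)[X,Y]=k(Z)[Q,Y]$. Hence $k(Z)[Q]$ is algebraically closed
in this ring and does not contain $Y$. It remains to see that $R \cap k(Z)[Q]=C$.
Let $p$ belong to the intersection, and write $c(Z)\,p=F(Z,Q)$, where $c \neq 0$ and $F$
are polynomials and $\deg c$ is minimal. If $z$ were a root of $c$, we would have
$F(z,Q(X,Y,z))=0$. Since $a$ and $b$ are coprime, $Q(X,Y,z)$ is not constant.
Thus $Z-z$ would divide $F$, against the minimality. So $c$ is constant.

(ii) The fiber is the plane curve $b(z)X+a(z)Y^m=q$. If $b(z) \neq 0$, it is an affine line.
If $b(z)=0$, then $a(z) \neq 0$, and $a(z)Y^m-q$ is a product of $m \geq 2$ linear factors. \cqfd

\st{Lemma 3.2.} Let $\varphi,\psi$ be commuting actions such that $R^{\varphi}=C$.
Then either $R^{\psi}=C$ or $R^{\psi} \cap C=k[Z]$.

\st{Proof.} The action $\psi$ preserves $C$. So the additive group acts, perhaps
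trivially, on $\A^2$, and $\pi$ is equivariant. By lemma 3.1, the set $\{b=0\}$ of
$\A^2$ is stable. It is a non-empty finite union of lines. The group being connected,
each of these lines $\{Z=z\}$ is stable. Hence $\psi_s(Z-z)=\chi(s)(Z-z)$ with
$\chi(s) \in k^*$. The polynomial $\chi$ has no root, so that $\chi=1$ and $Z \in R^{\psi}$.

If $R^{\psi} \cap C$ is larger than $k[Z]$, its transcendence degree is $2$.
Then $R^{\psi}$ and $C$ both equal its algebraic closure in $R$. \cqfd

\vskip4mm

The reason for giving $Z$ the weight zero appears in the next statement.

\st{Proposition 3.1.} Let $\varphi,\psi$ be commuting actions having a common invariant
$v \notin k[Z]$. Let $A \subseteq R^{\varphi}$ and $B \subseteq R^{\psi}$ be subalgebras
of transcendence degree $2$. If $\gr A \subseteq C$, then $\gr B \subseteq C$.

\st{Proof.} By lemma 2.4, $R^{\overline{\varphi}}=C$. By lemma 2.3, the actions
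$\overline{\varphi}$ and $\overline{\psi}$ commute and both fix $\overline{v}$.
By (\ref{zero}), $\overline{v} \notin k[Z]$. So lemma 3.2 gives $R^{\overline{\psi}}=C$,
and $\gr B \subseteq C$. \cqfd

\subs{2. The set $\W$.}

\noindent{\bf Definition.} Let $\W$ be the set of the $f \in \G$ such that
$\gr k[f_i,f_j] \subseteq C$ for all $i \neq j$.

\vskip4mm

Since $Y \notin C$, the identity does not belong to $\W$.

\st{Lemma 3.3.} If $f \in \G$ satisfies $\gr k[f_i,f_j] \subseteq C$ for one pair
$i \neq j$, then $f \in \W$. Consequently, $\T \circ \W \subseteq \W$.

\st{Proof.} Up to a permutation of the components, we have to show that
$\gr k[f_1,f_2] \subseteq C$ implies $\gr k[f_2,f_3] \subseteq C$.

\vskip2mm

\noindent \underline{First case.} $f_2 \notin k[Z]$.

The actions sending $(f_1,f_2,f_3)$ to $(f_1,f_2,f_3+s)$ and to $(f_1+s,f_2,f_3)$
commute and fix $f_2$. We apply proposition 3.1.

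\vskip2mm

\noindent \underline{Second case.} $f_2 \in k[Z]$.

Since $k[f_2]$ is algebraically closed in $R$, we have $k[f_2]=k[Z]$, and
$f_1,f_3 \notin k[Z]$. By (\ref{zero}), it suffices to show that $\overline{f_3} \in C$.
Suppose the contrary. We know that $\overline{f_1} \in C \setminus k[Z]$, and that
$k[Z]$ and $C$ are algebraically closed in $R$.
So $Z$, $\overline{f_1}$, $\overline{f_3}$ are algebraically independent.
The terms of highest weight of a polynomial in $Z,f_1,f_3$ therefore cannot cancel, and
\[ R=\gr k[Z,f_1,f_3]=k[Z,\overline{f_1},\overline{f_3}]. \]
In particular, $k[Z,\overline{f_1}]$ is algebraically closed in $R$, hence equal to $C$.
Thus $R$ is a polynomial ring in one variable over $C$, and all the fibers of $\pi$
are affine lines. As $b$ has a root, this contradicts lemma 3.1.

\vskip2mm

The last assertion holds because composing $f$ on the left with an elementary
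automorphism keeps two of its components. \cqfd

\st{Lemma 3.4.} If $f \in \W$ and $f \notin \HH_1$, then $\HH_1 \circ f \subseteq \W$.

\st{Proof.} Set $v:=f_3$ and $L:=k(v)$. By hypothesis, $v \notin k[Z]$.
The ring $R_L:=L[f_1,f_2]$ is obtained from $R$ by inverting the non-zero elements of $k[v]$.

\vskip2mm

\noindent \underline{Claim.} If $p,q \in R$ form a coordinate pair of $R_L$ and if
$\gr k[v,p] \subseteq C$, then $\gr k[v,q] \subseteq C$.

For a non-zero $c \in k[v]$, define automorphisms of the $L$-algebra $R_L$ by
\[ \varphi_s:\ (p,q) \mapsto (p,\,q+cs), \qquad \psi_s:\ (p,q) \mapsto (p+cs,\,q). \]
Each of them sends $x \in \{X,Y,Z\}$ to a finite sum $x+\sum_{j \geq 1}c^js^jx_j$,
where the $x_j \in R_L$ do not depend on $c$. Take for $c$ a common denominator of all
these $x_j$. Then $\varphi$ and $\psi$ restrict to commuting actions on $R$.
The first one fixes $k[v,p]$ and the second one fixes $k[v,q]$.
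The claim follows from proposition 3.1.

\vskip2mm

Now let $f' \in \HH_1 \circ f$. We have $k[f'_3]=k[v]$, so that $f'_1$ is a variable of $R_L$.
Join $f_1$ to $f'_1$ by a chain in $R_L$. Multiplying the intermediate terms by non-zero
elements of $k[v]$, we may assume that the chain lies in $R$.
Applying the claim along the chain, we get $\gr k[f'_3,f'_1] \subseteq C$.
By lemma 3.3, $f' \in \W$. \cqfd

\subs{3. The proof.}

The field $k$ is again arbitrary. Consider the bipartite graph whose vertices are the
cosets $\T \circ f$ and $\HH_1 \circ f$, and whose edges are the cosets $\T_1 \circ f$,
for $f \in \SG$. The edge $\T_1 \circ f$ joins $\T \circ f$ to $\HH_1 \circ f$.
This graph is connected, since $\T$ and $\HH_1$ generate $\SG$.
The group $\SG$ acts on it by composition on the right, with one edge as a fundamental domain.

We will show that there is no circuit, not even of length $2$.
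The absence of circuits of length $2$ means that $\T \cap \HH_1=\T_1$.
The graph being a tree, theorem 6 in I.4.1 of \cite{Se} then gives $\SG=\T *_{\T_1} \HH_1$.

\vskip2mm

Suppose that there is a circuit, i.e. a closed path with no repeated vertex or edge.
After a translation, we may assume that it goes through the vertex $\HH_1$, and that its two
edges at this vertex are $\T_1$ and $\T_1 \circ g$, where $g \in \HH_1 \setminus \T_1$.
Let $h$ and $Q$ be given by lemma 2.2. Translating by $h$ fixes the edge $\T_1$ and
replaces $g$ by $g \circ h$. So we may assume that $\overline{g_2} \in k[Z,Q]$.

The polynomial $Q$ remains a wild binomial over an algebraic closure of $k$.
Let $\W$ be the set which it defines over that field.
By (\ref{zero}) and lemma 3.3, applied to the pair $(g_2,g_3)$, we have $g \in \W$.

Let us follow the circuit from the edge $\T_1 \circ g$ to the edge $\T_1$, without crossing
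the vertex $\HH_1$. Let $\T_1 \circ f$ and $\T_1 \circ f'$ be two consecutive edges,
with $f \in \W$. If their common vertex is $\T \circ f$, then $f' \in \W$ by lemma 3.3.
If it is $\HH_1 \circ f$, then $f \notin \HH_1$, and $f' \in \W$ by lemma 3.4.
At the last edge, we get ${\rm id} \in \W$, which is false. \cqfd

\st{Proof of corollary 1.1.} Consider three homomorphisms from $\HH_1$, $\HH_2$, $\HH_3$
to some group, which agree on the pairwise intersections. We have to extend them to $\SG$.
By theorem 4.1 of \cite{Wr}, $\T$ is the amalgamated product of $\T \cap \HH_1=\T_1$,
$\HH_2$ and $\HH_3$ along their pairwise intersections. So the restrictions to these three
groups extend to $\T$. The extension agrees on $\T_1$ with the homomorphism given on $\HH_1$,
and the main theorem extends both to $\SG$. \cqfd

\sect{IV. FINITE ABELIAN SUBGROUPS.}

In this section, $k=\C$. The proof of the next proposition is modelled on the equivariant
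form, due to Kraft and Russell \cite{K-R}, of an argument of Sathaye \cite{Sa}.
The additional point is the third step, which handles the planes $Z=z$ moved by the group.

\st{Proposition 4.1.} Any finite abelian subgroup $\Gamma$ of $\HH_1$ is conjugate in
$\HH_1$ to a group of diagonal automorphisms.

\st{Proof.} Let $\Gamma$ act on $R$. After a translation, $Z$ is semi-invariant,
with character $\chi$. We look for semi-invariants $u,v$ such that $R=\C[Z,u,v]$.
Set $L:=\C(Z)$. Since $\Gamma$ is finite and abelian, every stable $\C$-subspace of
$L[X,Y]$ is spanned by semi-invariants.

\vskip2mm

\noindent \underline{First step.} There is a coordinate pair of $L[X,Y]$ made of
semi-invariants of $R$.

The vertices of the Bass--Serre tree of the automorphism group of $L[X,Y]$ are the spaces
$L+Lp$ and $L+Lp+Lq$, where $(p,q)$ is a coordinate pair. Its edges are the inclusions.
The group $\Gamma$ preserves $L$, so that it acts on this tree without inversion.
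Being finite, it fixes a vertex.

If $L+Lp+Lq$ is stable, choose semi-invariants $u,v$ such that $1,u,v$ is an $L$-basis of it.
If $L+Lp$ is stable, choose a semi-invariant $u \notin L$ in it. The space $L[u]+Lq$
consists of $L[u]$ and of all the $q'$ such that $(u,q')$ is a coordinate pair.
It is therefore stable, and we choose a semi-invariant $v \notin L[u]$ in it.
In both cases, we clear the denominators of $u$ and $v$ with an invariant element of $\C[Z]$.

\vskip2mm

The Jacobian determinant $J$ of such a pair with respect to $X,Y$ is a non-zero element
of $\C[Z]$. Choose $(u,v)$ with $\deg J$ minimal, and suppose that $\C[Z,u,v] \neq R$.

\vskip2mm

\noindent \underline{Second step.} A variable vanishes on the image of some plane $Z=z$.

Some $x \in \{X,Y\}$ is not in $\C[Z,u,v]$. Write $c(Z)\,x=F(Z,u,v)$, where $c \neq 0$
and $F \in \C[Z,U,V]$, with $\deg c$ minimal. Then $c$ has a root $z$, and
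$F_z:=F(z,U,V)$ is non-zero. Let $\theta:\A^2 \to \A^2$ be the restriction of $(u,v)$
to the plane $Z=z$. We have $F_z \circ \theta=0$, so that $F_z$ is not constant.

As $F$ is a variable of $L[U,V]$, the derivation
$\frac{\partial F}{\partial V}\partial_U-\frac{\partial F}{\partial U}\partial_V$
is locally nilpotent. At $Z=z$, it gives a non-zero locally nilpotent derivation of
$\C[U,V]$ which kills $F_z$. By Rentschler's theorem \cite{Re}, the kernel of such a
derivation is $\C[P]$ for some variable $P$. So $F_z \in \C[P]$ (compare \cite{Fu2}).
Adding a constant to $P$, we get $P \circ \theta=0$.

Let $\Gamma_z$ be the stabilizer of the plane $Z=z$. It acts diagonally on $U,V$
through the characters of $u,v$, and $\theta$ is equivariant.
If the image of $\theta$ is dense in the curve $P=0$, then $P$ is semi-invariant
under $\Gamma_z$. Otherwise, the image is a fixed point $(u_0,v_0)$, and we replace $P$
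by the semi-invariant $U-u_0$.

\vskip2mm

\noindent \underline{Third step.} Reduction to the case $P=U$.

Assume that $U$ and $V^m$ have the same character under $\Gamma_z$, where $m \geq 0$.
We claim that there is a monomial $\mu \in \C[Z]$ such that $\mu(z)=1$ and such that
$u$ and $\mu v^m$ have the same character under $\Gamma$.
If $z=0$, then $\Gamma_z=\Gamma$ and we take $\mu=1$.
If $z \neq 0$, then $\Gamma_z=\ker \chi$. The character of $u/v^m$ is then a power
$\chi^j$ with $j \geq 0$, and we take $\mu=(Z/z)^j$.

For any $\lambda \in \C$, we may therefore replace $u$ by the semi-invariant
$u+\lambda \mu v^m$. This keeps $J$ and turns $P$ into $P(U-\lambda V^m,V)$.
We may also exchange $u$ and $v$.

If $\deg P \geq 2$, apply lemma 2.1. The form $\ell$ is semi-invariant under $\Gamma_z$,
so that our moves with $m=1$ bring us to $\ell=V$. The polynomial $U+\lambda V^m$ of the
lemma is semi-invariant too, and the corresponding move lowers $\deg P$.
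We thus reach $\deg P=1$. Moves with $m=1$ and $m=0$ then make $P$ proportional to $U$.

\vskip2mm

Now $u$ vanishes on the plane $Z=z$, hence on all its images under $\Gamma$.
So $u$ is divisible by the semi-invariant $\prod (Z-z')$, where $z'$ runs over the orbit of $z$.
Dividing $u$ by this product lowers $\deg J$, a contradiction. \cqfd

\st{Corollary 4.1.} Any finite abelian subgroup of $\SG$ is conjugate in $\G$ to a group
of diagonal automorphisms.

\st{Proof.} By the main theorem and I.4.3 of \cite{Se}, it is conjugate to a subgroup
of $\T$ or of $\HH_1$. In the first case, it is conjugate to a subgroup of ${\rm GL}_3(\C)$
by \cite{L-P}, hence to a diagonal group. In the second case, we use proposition 4.1. \cqfd

\vskip8mm

\end{document}
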